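\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{con}{Conjecture}[section]
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\newcommand{\dd}{\mathbf d}
\newcommand{\ww}{\mathbf w}
\newcommand{\pp}{\mathbf p}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}:}

\begin{document}

\title{On the Golden Root of Flow and Chromatic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\tau$ be the golden ratio. We prove that, with finitely many exceptions, a cyclically $4$-edge-connected planar cubic graph has exactly one flow root in $(2,2.62]$, and that this root is simple and exponentially close to $\tau^2=2.618\cdots$. Equivalently, the ``golden root'' observed by Berman and Tutte in 1969 is present in the chromatic polynomial of every large $4$-connected plane triangulation. This proves Woodall's conjecture that, for each $\varepsilon>0$, only finitely many such triangulations have a chromatic root in $(2,\tau^2-\varepsilon)$. It follows that $\tau^2$ is the smallest accumulation point of real flow roots of planar cubic graphs. We also show that a cyclically $4$-edge-connected cubic graph with crossing number $1$ has no flow root in $(2,2.62]$.
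\end{abstract}

\section{Introduction}

All graphs in this paper are finite. We write $P(G,q)$ and $F(G,q)$ for the chromatic and flow polynomials of a graph $G$, and call their zeros {\it chromatic roots} and {\it flow roots}. A {\it triangulation} is a simple plane graph whose faces are all triangles. A connected cubic graph is {\it cyclically $4$-edge-connected} if no set of at most three edges separates two cycles. The planar graphs of this kind with at least eight vertices are exactly the duals $T^*$ of the $4$-connected triangulations $T$. Since $P(T,q)=qF(T^*,q)$, a statement about either family is also a statement about the other.

For general graphs, the zero-free intervals of flow polynomials end soon after $1$. Dong~\cite{dong1} showed how the interval starting at $1$ shrinks as the number of vertices of degree more than $3$ grows. Cubic graphs behave much better. Birkhoff and Lewis~\cite{bir} proved that triangulations have no chromatic roots in $(1,2)$. Woodall~\cite{woo} proved the same for $(2,2.546\cdots)$, where the right end is a chromatic root of the octahedron. Jackson~\cite{jac3,jac4} extended both results to the flow roots of all bridgeless cubic graphs.

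Just beyond this interval lies $\tau^2=2.618\cdots$, where $\tau=(1+\sqrt5)/2$. Berman and Tutte~\cite{ber} noticed in computations that triangulations tend to have a real chromatic root very near $\tau^2$, which they named the {\it golden root}. Tutte~\cite{tut} then proved that
\begin{equation}\label{tutte}
0<|P(T,\tau^2)|\le \tau^{5-n}
\end{equation}
for every triangulation $T$ with $n$ vertices. This does not force a root near $\tau^2$. As Jackson~\cite{jac2} points out, gluing octahedra along triangles gives arbitrarily large triangulations whose only root in $(2,3)$ is $2.546\cdots$. Roots tending to $\tau^2$ are known for particular recursive families (see Shrock and Xu~\cite{shr}), and Mactabi~\cite{mac} has recently constructed such a family for each non-integral Beraha number. For arbitrary $4$-connected triangulations, Woodall made the following conjecture.

\begin{con}[Woodall; see~\cite{jac2}]\label{con-w}\quad
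\begin{enumerate}
\item For each $\varepsilon>0$, only finitely many $4$-connected triangulations have a chromatic root in $(2,\tau^2-\varepsilon)$.
\item No $4$-connected triangulation has more than one chromatic root in $(2,\tau^2)$.
\end{enumerate}
\end{con}

Jackson~\cite{jac2,jac4} conjectured both statements for the flow roots of all cyclically $4$-edge-connected cubic graphs; see also the survey~\cite{dong2}.

The main purpose of this paper is to prove that the golden root exists and is unique in every large $4$-connected triangulation.

\begin{theo}\label{main}
There are constants $n_0$ and $\theta\in(0,1)$ such that every $4$-connected triangulation $T$ with $n\ge n_0$ vertices has exactly one chromatic root in $(2,2.62]$. This root is simple and differs from $\tau^2$ by at most $\theta^n$. The same holds for the flow roots of the cubic graph $T^*$.
\end{theo}

Theorem~\ref{main} proves Conjecture~\ref{con-w}(i), and it proves Conjecture~\ref{con-w}(ii) up to finitely many possible exceptions. The glued octahedra show that $4$-connectivity is needed, and bipyramids show that the convergence cannot be faster than exponential. We do not estimate $n_0$. For non-planar graphs we settle Jackson's conjectures only when the crossing number is $1$ (Theorem~\ref{cross}).

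The proof does not rely on (\ref{tutte}). In Section~\ref{sec2} we represent each triangulated disc bounded by a $4$-cycle by a vector in a $3$-dimensional space. This space contains a vector $\omega$ whose pairing with any vector has the factor $q^2-3q+1$, which changes sign at $\tau^2$. In Section~\ref{sec3} we show how to write a disc as a positive combination of smaller discs without losing connectivity. In Section~\ref{sec4} we deduce that the vectors lie in a fixed cone around $\omega$. In Section~\ref{sec5} we split off a fixed fraction of $\omega$ at each reduction, as in Doeblin's argument for Markov chains, and show that the remainder is exponentially small. Section~\ref{sec6} completes the proof.

\section{Some basic results on discs}\label{sec2}

We need two known results on flow polynomials. The planar case of the first is due to Birkhoff and Lewis~\cite{bir} and Woodall~\cite{woo}.

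\begin{theo}[\cite{jac4}]\label{known}
A bridgeless cubic graph has no flow roots in $(-\infty,2.546)$ other than $1$ and $2$.
\end{theo}

\begin{lem}[\cite{jac3}]\label{factor}
Let $G$ be a bridgeless connected graph with an edge-cut of size $2$ or $3$, and let $G_1,G_2$ be obtained by contracting one side or the other to a vertex. Then $F(G_1,q)F(G_2,q)$ equals $(q-1)F(G,q)$ or $(q-1)(q-2)F(G,q)$, respectively.
\end{lem}

In view of Theorem~\ref{known}, we put
\[
t=q-2,\qquad s=1-t,\qquad \eta=1-t-t^2=-(q^2-3q+1),
\]
and assume from now on that $t\in J=[0.54,0.62]$. On $J$ we have
\begin{equation}\label{ineq}
s\ge0.38,\qquad 2t>1,\qquad t<2s,\qquad t^2<2s^2(1+s).
\end{equation}
All constants below are independent of $t\in J$ and of the graphs considered. For a triangulation $T$ with $n$ vertices, let
\[
Q(T)=\frac{(-1)^{n-3}P(T,q)}{q(q-1)(q-2)}.
\]

A {\it disc} is a simple plane graph $X$ whose outer face is bounded by a cycle, its {\it boundary}, and whose other faces are triangles. The vertices not on the boundary are {\it inner}, and $k(X)$ is their number. The number of extensions to $X$ of a proper $q$-colouring of the boundary is a polynomial in $q$, which depends only on the partition of the boundary into colour classes. The {\it vector} $[X]$ is $(-1)^{k(X)}$ times this polynomial, regarded as a function of the partition. Identities between vectors are obtained by counting for large integers $q$, and then hold for all $t\in J$.

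Suppose that a cycle $C$ of $X$ bounds a disc $Y$. Summing over the colours of the vertices not inside $C$ gives $[X]=\Lambda([Y])$, where the linear map $\Lambda$ does not change when $Y$ is replaced by another disc. Suppose instead that we delete everything inside $C$, identify two non-adjacent vertices of $C$ and merge parallel edges. If the result is a disc with the same boundary as $X$, then its vector is $\Lambda(-e)$, where $e$ is the indicator that these two vertices have the same colour. Similarly, $Q(T)$ is linear in the vector of any disc in $T$.

A {\it quad} is a disc bounded by a $4$-cycle $u_1u_2u_3u_4$. For $i=1,2$, let $e_i$ be the indicator that $u_i$ and $u_{i+2}$ have the same colour, and let $\cV$ be the span of $1,e_1,e_2$. The extension count of any plane graph drawn in the $4$-cycle belongs to $\cV$. This follows by inclusion--exclusion over the edges, since a path from $u_1$ to $u_3$ meets every path from $u_2$ to $u_4$.

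Let $D_i$ be the quad with no inner vertex and with the diagonal $u_iu_{i+2}$, and let $W$ be the wheel with four spokes. Their vectors
\[
\dd_1=1-e_1,\qquad \dd_2=1-e_2,\qquad \ww=1+s-e_1-e_2
\]
form a basis of $\cV$. We write $x=(x_0,x_1,x_2)$ for $x_0\ww+x_1\dd_1+x_2\dd_2$, and put
\[
\alpha(x)=(1+s)x_0+x_1+x_2 .
\]
Relabelling the boundary can only interchange $x_1$ and $x_2$, and all cones defined below are invariant under this interchange. If $v$ is an inner vertex of degree $4$ in a quad $X$, then $\Lambda_{X,v}:\cV\to\cV$ denotes the map $\Lambda$ for the wheel centred at $v$. Thus $\Lambda_{X,v}(\ww)=[X]$.

For $x,y\in\cV$, let
\[
\langle x,y\rangle=-\frac{1}{q(q-1)(q-2)}\sum_c x(c)y(c),
\]
where $c$ runs over the proper colourings of the $4$-cycle. If $T$ is obtained by gluing quads $X$ and $Y$ along their boundaries, then $Q(T)=\langle[X],[Y]\rangle$. The chromatic polynomials of $K_4-e$, $K_4$, $K_5-e$ and the octahedron give
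\begin{equation}\label{gram}
\langle\dd_i,\dd_i\rangle=-t,\quad \langle\dd_1,\dd_2\rangle=s,\quad
\langle\dd_i,\ww\rangle=s^2,\quad \langle\ww,\ww\rangle=s^3+2s-1 .
\end{equation}
We shall use two special vectors:
\begin{align*}
\omega&=(1,t,t)=2+t-(1+t)(e_1+e_2),\\
\pp&=\frac1{10t}\,(4t-2,\;1+s^2,\;1+s^2)=\frac{3-t}5-\frac{2+t}{10}(e_1+e_2).
\end{align*}
By (\ref{gram}),
\begin{equation}\label{omega}
\langle\omega,x\rangle=\eta\,\alpha(x)\qquad\text{for all }x\in\cV .
\end{equation}
At $q=\tau^2$ this is Tutte's linear identity~\cite{tut} (see also~\cite{fen}).

Next we record reductions of vertices of degrees $4$ and $5$, of the type introduced by Birkhoff and Lewis~\cite{bir}. For degree $4$, we have
\begin{equation}\label{red4}
\ww=\dd_2+s\,\dd_1+t(-e_1),\qquad \omega=(1+t)\dd_2+\dd_1+t(-e_1).
\end{equation}

For degree $5$, consider a cycle $v_1\cdots v_5$, with indices modulo $5$. Let $f_j$ be the indicator that $v_{j-1}$ and $v_{j+1}$ have the same colour, and note that $f_jf_{j+2}=0$. The wheel on this cycle has vector $3-t-\sum_i f_i$, and the disc formed by the two chords at $v_j$ has vector $\varphi_j=1-f_{j-1}-f_{j+1}$. Let $L_j(x)$ be the vector obtained by adding the chord $v_{j-1}v_{j+1}$ and placing $x$ in the resulting quadrilateral. If $x=a-b(e_1+e_2)$, then $L_j(x)=a-af_j-b(f_{j-2}+f_{j+2})$. Hence
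\begin{equation}\label{sum5}
\sum_jL_j(\pp)=3-t-\sum_if_i,\qquad \sum_jL_j(\omega)=5(2+t)-(4+3t)\sum_if_i .
\end{equation}
Moreover, for every $j$ and all real $a,b$, with $c=a-2b$,
\begin{equation}\label{red5}
a-b\sum_if_i=c(\varphi_{j-1}+\varphi_j+\varphi_{j+1})+(b-c)(\varphi_{j-2}+\varphi_{j+2})+(b-2c)(-f_j).
\end{equation}
For the two vectors in (\ref{sum5}), the triples $(c,b-c,b-2c)$ are $(s,t,2t-1)$ and $(2-t,2+4t,5t)$. All these numbers are positive.

We end this section with the series product of quads, which is also used in~\cite{mac}. Let $X\circ Y$ be obtained by identifying the path $u_1u_4u_3$ of $X$ with the path $u_1u_2u_3$ of $Y$, so that $k(X\circ Y)=k(X)+k(Y)+1$. Summing over the colour of the new inner vertex and changing the sign defines an associative bilinear product with $[X\circ Y]=[X]\circ[Y]$. Direct counting gives
\[
\dd_2\circ\dd_2=\ww,\quad \dd_1\circ\dd_2=\dd_2\circ\dd_1=s\,\dd_1,\quad
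\dd_1\circ\dd_1=-t\,\dd_1,\quad \dd_2\circ e_1=-t\,e_1 .
\]
Together with (\ref{red4}), this yields the powers
\begin{equation}\label{powers}
\dd_2^{\,2}=(1,0,0),\qquad \dd_2^{\,3}=(s,s,t),\qquad \dd_2^{\,4}=(s^2+t,\,2s^2,\,st).
\end{equation}
Thus $\cV$ is a commutative algebra. Also
\begin{equation}\label{selfadj}
\langle y,x\circ z\rangle=\langle x\circ y,z\rangle,
\end{equation}
because both sides describe three quads placed in a ring between $u_1$ and $u_3$.

\section{How to reduce a proper quad}\label{sec3}

A quad is {\it proper} if each of its $3$-cycles bounds a face. In a proper quad $X$, every inner vertex has degree at least $4$ and its neighbours induce a cycle. If $k(X)\ge1$, then the boundary has no chord, and if $k(X)=1$, then $X=W$.

A proper quad $X$ is {\it composite} if some inner vertex is adjacent to two opposite boundary vertices. In that case, after relabelling, $X=Y\circ Z$ for proper quads $Y$ and $Z$ different from $D_1$. It is {\it prime} if $k(X)\ge1$ and it is not composite. In a prime quad, the third vertices of the triangles on the four boundary edges are inner and distinct. So $k(X)\ge4$, every boundary vertex has degree at least $4$, and Euler's formula gives
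\begin{equation}\label{euler}
\sum_{v\text{ inner}}(6-\deg v)=\sum_{i=1}^4\deg u_i-10\ge6 .
\end{equation}

A {\it subquad} of $X$ is a quad bounded by a $4$-cycle of $X$ other than the boundary. A subquad $Y$ is {\it large} if $k(Y)\ge2$, and {\it maximal} if it lies in no other subquad. A prime quad without large subquads is {\it reduced}.

\begin{lem}\label{subst}
Let $Y$ be a subquad of a proper quad $X$, with $k(Y)\ge1$ and boundary $C$. Let $X_0,X_1,X_2$ be obtained by replacing $Y$ with $W,D_1,D_2$, respectively. Then $X_0$ is a proper quad with $k(X_0)\ge2$. If $X$ is prime and $Y$ is maximal, then also
\begin{enumerate}
\item two opposite vertices of $C$ have no common neighbour outside $C$;
\item no inner vertex of $X$ of degree $4$ lies on $C$; and
\item $X_1$ and $X_2$ are proper quads with $k(X)-k(Y)\ge3$ inner vertices.
\end{enumerate}
\end{lem}

\begin{proof}
Write $C=abcd$. A chord of $C$, on either side, would lie on a $3$-cycle with an inner vertex of $Y$ inside. So $C$ has no chord, and $X_0$ is proper. As $C$ contains an inner vertex of $X$, we have $k(X_0)\ge2$.

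Now let $X$ be prime and $Y$ be maximal. Suppose that $z$ lies outside $C$ and is adjacent to $a$ and $c$. One of the cycles $abcz$ and $adcz$, say the first, encloses $Y$. By maximality it is the boundary of $X$. Then $d$ is an inner vertex adjacent to two opposite boundary vertices, a contradiction. This proves (i).

If $b$ is an inner vertex of degree $4$, then it has one neighbour on each side of $C$, and both are adjacent to $a$ and $c$. So (ii) follows from (i).

By (i), $X_1$ and $X_2$ are proper. If $C$ contained two opposite boundary vertices of $X$, they would be opposite on $C$, and an inner vertex of $X$ on $C$ would be adjacent to both. So $X_0$ is prime, whence $k(X_0)\ge4$ and (iii) holds.
\end{proof}

Let $A$ be the quad with four inner vertices $a_1,\dots,a_4$, in which $a_i$ is adjacent to $u_i$, $u_{i+1}$ and $a_{i+1}$ (indices modulo $4$), and $a_2$ is adjacent to $a_4$. The next lemma is the main structural step.

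\begin{lem}\label{contract}
Let $X\ne A$ be a reduced quad. Let $v$ be any inner vertex of degree $4$ or, if there is none, of degree $5$. Let $N[v]$ consist of $v$ and its neighbours.
\begin{enumerate}
\item Two non-adjacent neighbours of $v$ have no common neighbour outside $N[v]$.
\item There are two non-adjacent neighbours of $v$ whose identification in $X-v$ gives a quad $X'$ with $[X']=s^j[X'']$, where $0\le j\le4$ and $X''$ is a proper quad with $k(X'')=k(X)-2-j\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\deg v=4$, then the wheel at $v$ is a maximal subquad, and (i) follows from Lemma~\ref{subst}. If $\deg v=5$, such a common neighbour gives a $4$-cycle through $v$ with a neighbour of $v$ inside. As $X$ is reduced, this cycle encloses a single vertex, which has degree $4$. This is a contradiction, so (i) holds.

Let $v_1,v_2,\dots$ be the neighbours of $v$ in cyclic order. A {\it detour} is a path $v_izz'v_{i\pm2}$ with $z,z'\notin N[v]$. It is {\it heavy} if the $5$-cycle that it forms with $v$ has at least three vertices inside.

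\step{Claim 1} Let $a,b,c$ be consecutive neighbours of $v$, and let $azz'c$ be a heavy detour with $z$ adjacent to $b$. Then $b$ is a boundary vertex and $a$ is an inner vertex.

The triangles $zab$, $avb$ and $bvc$ are faces. Their union is one of the three regions formed by the paths $zavc$, $zbc$ and $zz'c$. Suppose that the outer face lies in the region bounded by $zavcz'$. Then the vertices inside this $5$-cycle are $b$ and the inner vertices of the subquad bounded by $zbcz'$. There are at most two of them, a contradiction. So the outer face lies in the region bounded by $zbcz'$, and this $4$-cycle has $a$ and $v$ inside. As $X$ is reduced, it is the boundary of $X$. Thus Claim~1 holds.

\step{Claim 2} Some two non-adjacent neighbours of $v$ are joined by no heavy detour.

If $\deg v=5$, we may choose the labels so that $v_2$ and $v_3$ are inner, because $v$ has at most two neighbours on the boundary. Suppose that there are heavy detours from $v_1$ to $v_3$ and from $v_2$ to $v_4$. By planarity they share a vertex $z\notin N[v]$. On each detour $z$ is next to one end, and these two ends are adjacent by (i).

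If $\deg v=4$, we may assume that these ends are $v_1$ and $v_2$. By Claim~1, the first detour shows that $v_1$ is inner and the second shows that it is not. If $\deg v=5$, the two ends are $\{v_1,v_2\}$, $\{v_2,v_3\}$ or $\{v_3,v_4\}$, and Claim~1 puts $v_2$ or $v_3$ on the boundary. Both cases are contradictory, so Claim~2 holds.

\medskip
Relabel so that the pair in Claim~2 is $v_1,v_3$, and let $X'$ be obtained by identifying them in $X-v$ and merging parallel edges. As $X$ is prime, they are not both boundary vertices. Hence, by (i), $X'$ is a quad.

A $3$-cycle of $X'$ which is not a face comes from a path $v_1zz'v_3$ in which $z$ is not adjacent to $v_3$ and $z'$ is not adjacent to $v_1$. If $z$ or $z'$ is in $N[v]$, then $\deg v=5$ and, by (i), the path is $v_1v_5v_4v_3$, which gives a face. So the path is a detour. The $3$-cycle therefore has at most two vertices inside, and one of them is $v_2$ or $v_4$. Hence there are at most two maximal non-facial $3$-cycles, and they enclose $j\le4$ vertices in total. These vertices can be deleted one by one, each having degree $3$ when deleted, and each deletion gives a factor $-(q-3)=s$. The result is a proper quad $X''$ with $[X']=s^j[X'']$.

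\step{Claim 3} The pair can be chosen so that $k(X'')\ge1$.

Suppose first that $\deg v=5$. Then $k(X)\ge6$ by (\ref{euler}). A $5$-cycle with exactly two vertices inside has eight edges inside, so these two vertices have degree sum at most $9$, which is impossible here. Thus $j\le2$ and $k(X'')\ge2$.

Now suppose that $\deg v=4$ and $k(X'')=0$. Then the boundary of $X'$ has a chord, so we may assume that $v_1=u_1$ and that $v_3$ is adjacent to $u_3$. The path $u_1vv_3u_3$ splits $X$ into two discs, each with at most two inner vertices. Let $v_2$ and $u_2$ belong to the same disc. If $v_2=u_2$, this disc has no inner vertex. Otherwise $v_2$ is inner, is not adjacent to $u_3$, and has degree at least $5$ by (i). So its neighbours are $u_1,v,v_3,u_2$ and a second inner vertex, whose neighbours must be $v_2,v_3,u_3,u_2$. The same alternative holds for $v_4$ and $u_4$.

As $X$ is prime, at least one of the two discs has inner vertices. If exactly one does, then $X=A$. If both do, then $k(X)=6$ and there is no detour from $v_2$ to $v_4$. Using this pair instead gives $k(X'')=4$. This proves Claim~3 and the lemma.
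\end{proof}

\begin{lem}\label{expand}
Let $X\ne A$ be a reduced quad with $k$ inner vertices. Then there are proper quads $X_1,\dots,X_m$, where $m\in\{3,6\}$, and a vector $g$ such that
\begin{equation}\label{exp}
[X]=\sum_i c_i[X_i],\qquad g=\sum_i c_i'[X_i],
\end{equation}
and the following hold:
\begin{enumerate}
\item $k(X_i)=k-1$ for $i<m$, and $\max\{1,k-6\}\le k(X_m)\le k-2$;
\item all $c_i$ and $c_i'$ belong to a fixed finite set of polynomials in $t$ which are positive on $J$; and
\item $g$ is a sum of vectors of the form $\Lambda_{Y,v}(\omega)$ with $Y$ proper.
\end{enumerate}
If $v$ is any inner vertex of $X$ of degree $4$, we may take $g=\Lambda_{X,v}(\omega)$, with $c_i\ge s\,c_i'$ for all $i$.
\end{lem}

\begin{proof}
By (\ref{euler}), there is a vertex $v$ as in Lemma~\ref{contract}. Let $X_1,\dots,X_{m-1}$ be obtained by deleting $v$ and triangulating the resulting face by chords in all possible ways. They are proper by Lemma~\ref{contract}(i). Let $X_m=X''$.

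If $\deg v=4$, apply $\Lambda_{X,v}$ to (\ref{red4}), with $e_1$ corresponding to the identified pair. If $\deg v=5$, let $Y_j$ be obtained from $X$ by replacing the edge $vv_j$ with $v_{j-1}v_{j+1}$. By Lemma~\ref{contract}(i), $Y_j$ is proper, and $v$ has degree $4$ in it. Put $g=\sum_j\Lambda_{Y_j,v}(\omega)$, and apply (\ref{sum5}) and (\ref{red5}), with the last term of (\ref{red5}) corresponding to the identified pair.
\end{proof}

\section{A theorem on a cone}\label{sec4}

Let $\cN$ be the convex cone of vectors $x\in\cV$ satisfying
\[
x_0,x_1,x_2\ge0,\qquad tx_1\le2s(x_2+sx_0),\qquad tx_2\le2s(x_1+sx_0),\qquad x_1+x_2\le20x_0 .
\]
We call $x$ {\it interior} if all these inequalities are strict, and write $x\preceq y$ if $y-x\in\cN$. Clearly $\ww\in\cN$. The vectors $\omega$ and $\pp$ are interior, since $t<2s$ and $2(1+s^2)<3<20(4t-2)$.

\begin{lem}\label{product}
If $x\in\cN\cup\{\dd_2\}$ and $y\in\cN$ are non-zero, then $x\circ y$ is interior.
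\end{lem}

\begin{proof}
For $j\ge1$ and $0\le\mu\le2/t$, let $h_j(\mu)=\dd_2^{\,j}+\mu s^j\dd_1$. The inequality $tx_1\le2s(x_2+sx_0)$ says that $x=x_2h_1(\mu)+x_0h_2(\mu)$ for some such $\mu$, and similarly for $y$. We have
\[
h_i(\mu)\circ h_j(\mu')=h_{i+j}(\mu''),\qquad\text{where }1-t\mu''=(1-t\mu)(1-t\mu'),
\]
so again $0\le\mu''\le2/t$. Thus $x\circ y$ is a non-negative combination of $h_2(\mu'')$, $h_3(\mu'')$ and $h_4(\mu'')$. As $y_0>0$, one of the last two has a positive coefficient. By (\ref{powers}),
\[
h_2(\mu)=(1,\mu s^2,0),\qquad h_3(\mu)=(s,\,s+\mu s^3,\,t),\qquad h_4(\mu)=(s^2+t,\,2s^2+\mu s^4,\,st).
\]
The first vector lies in $\cN$. For the other two, the coordinates are positive and $x_1+x_2<2<20x_0$. The two remaining inequalities are strict for $h_3(\mu)$ because
\[
st+2s^3<2s(t+s^2)\quad\text{and}\quad t^2<2s^2(1+s),
\]
and for $h_4(\mu)$ because
\[
2s^2t+2s^4<2s(2st+s^3)\quad\text{and}\quad st^2<2s^2t .
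\]
Here we have used (\ref{ineq}). So $h_3(\mu)$ and $h_4(\mu)$ are interior, and the result follows.
\end{proof}

\begin{theo}\label{cone}
If $X$ is a proper quad with $k(X)\ge2$, then $[X]$ is interior.
\end{theo}

\begin{proof}
We use induction on $k=k(X)$. The three cases below will be used again later.

\step{Case 1} $X$ is composite.

Then $X=Y\circ Z$, where $[Y]$ and $[Z]$ are non-zero members of $\cN\cup\{\dd_2\}$, not both equal to $\dd_2$. Lemma~\ref{product} applies.

\step{Case 2} $X$ is prime but not reduced.

Then $X$ has a subquad $Y$ which is maximal and large. With $[Y]=(y_0,y_1,y_2)$ and the notation of Lemma~\ref{subst},
\begin{equation}\label{case2}
[X]=y_0[X_0]+y_1[X_1]+y_2[X_2],\qquad 3\le k-k(Y)\le k(X_i)\le k-k(Y)+1<k .
\end{equation}
By induction, the $y_i$ are positive and the $[X_i]$ are interior.

\step{Case 3} $X$ is reduced.

If $X\ne A$, then in (\ref{exp}) the vectors $[X_i]$ with $i<m$ are interior and $[X_m]\in\cN$, so $[X]$ is interior.

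For $X=A$, apply (\ref{red4}) at $a_1$. Replacing $a_1$ by the edge $u_1a_2$ gives the vector $\dd_2\circ(s,t,s)=(s+s^2,s,st)$, where $(s,t,s)$ is $\dd_2^{\,3}$ with its boundary rotated. By symmetry, the edge $u_2a_4$ gives $(s+s^2,st,s)$. Identifying $u_1$ with $a_2$ gives $s^2\dd_1$. Hence
\[
[A]=s\bigl((1+s)^2,\;1+st,\;1+st\bigr),
\]
which is interior.
\end{proof}

For $\delta>0$, let $\cN_\delta$ be the convex cone $\{x\in\cN:\ \delta\alpha(x)\omega\preceq x\}$. We fix $\delta\in(0,0.38]$ so small that the following hold for all $t\in J$:
\begin{itemize}
\item[(a)] $\pp\in\cN_\delta$, and $\delta x\preceq\alpha(x)\omega$ for all $x\in\cN$;
\item[(b)] $x\circ y\in\cN_\delta$ and $x\circ(\ww-\delta\omega)\in\cN$ for all $x\in\cN\cup\{\dd_2\}$ and $y\in\cN$;
\item[(c)] $[X]\in\cN_\delta$ for all proper quads $X$ with $2\le k(X)\le7$; and
\item[(d)] $\Lambda_{A,v}(\ww-\delta\omega)\in\cN$ for $v=a_1,a_3$.
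\end{itemize}
This is possible by compactness. Indeed, we may normalize $\alpha(x)=\alpha(y)=1$. Each condition then asks that a perturbation of size $O(\delta)$ of one of the interior vectors $\pp$, $\omega$, $x\circ y$ or $[X]$ remain in $\cN$.

\begin{cor}\label{uniform}
If $X$ is a proper quad with $k(X)\ge2$, then $[X]\in\cN_\delta$.
\end{cor}

\begin{proof}
Repeat the induction above. By (c) we may assume that $k(X)\ge8$. Case~1 follows from (b). In Cases~2 and~3, every $X_i$ has at least two inner vertices.
\end{proof}

The vector $\ww$ is not interior, so we also need the larger convex cone $\cN^+$ generated by $\cN$ and $\ww-\delta\omega$. Note that $\alpha\ge0$ on $\cN^+$.

\begin{lem}\label{hole}
If $X\ne W$ is a proper quad and $v$ is an inner vertex of degree $4$, then $\Lambda_{X,v}(\cN^+)\subseteq\cN$.
\end{lem}

\begin{proof}
We use induction on $k(X)$. Suppose first that $v$ is an inner vertex of a large subquad $Y$. Let $X_0$ be as in Lemma~\ref{subst}, with new vertex $v_0$. Then $\Lambda_{X,v}=\Lambda_{X_0,v_0}\Lambda_{Y,v}$, and the induction hypothesis applies to both factors. So assume that $v$ is inside no large subquad.

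Let $X$ be composite. If $v$ is adjacent to two opposite boundary vertices, then $X$ is a product of the wheel at $v$ and one or two other proper quads. Otherwise $v$ is an inner vertex of a factor of $X$, and this factor must be $W$. In both cases $\Lambda_{X,v}(y)=x\circ y$ for a fixed $x\in\cN\cup\{\dd_2\}$, and (b) applies.

Let $X$ be prime but not reduced, and take $Y$ as in (\ref{case2}). By Lemma~\ref{subst}(ii), $v$ lies outside $Y$. So $\Lambda_{X,v}=\sum_iy_i\Lambda_{X_i,v}$, and the induction hypothesis applies.

Finally, let $X$ be reduced. By Lemma~\ref{subst}(iii) and Theorem~\ref{cone}, $\Lambda_{X,v}$ maps $\ww,\dd_1,\dd_2$ into $\cN$, so it maps $\cN$ into $\cN$. If $X\ne A$, then Lemma~\ref{expand} and $\delta\le s$ give
\[
\Lambda_{X,v}(\ww-\delta\omega)=\sum_i(c_i-\delta c_i')[X_i]\in\cN .
\]
For $X=A$ we use (d).
\end{proof}

\section{A theorem on exponential decay}\label{sec5}

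The vectors whose pairings have the sign that we want form the convex cone
\[
\cM=\{g\in\cV:\ \eta\langle y,g\rangle\ge0\text{ for all }y\in\cN^+\}.
\]
By (\ref{omega}), $\omega\in\cM$.

\begin{lem}\label{dual}
The cone $\cM$ is preserved by the map $g\mapsto x\circ g$ for each $x\in\cN\cup\{\dd_2\}$, and by each map $\Lambda_{X,v}$ with $X$ proper.
\end{lem}

\begin{proof}
The first statement follows from (\ref{selfadj}) and (b). For the second, we may assume that $X\ne W$. Add a vertex $r$ in the outer face of $X$ and join it to the boundary. Every $3$-cycle of the resulting triangulation $T$ is a face. Hence $Y=T-v$, drawn with the neighbours of $v$ on the outer face, is a proper quad. It differs from $W$, and $r$ is an inner vertex of $Y$ of degree $4$. For $y\in\cN^+$ and $g\in\cM$,
\[
\langle y,\Lambda_{X,v}(g)\rangle=\langle\Lambda_{Y,r}(y),g\rangle,
\]
because both sides are obtained from $Q(T)$ by replacing the wheels at $r$ and $v$ with $y$ and $g$. As $\Lambda_{Y,r}(y)\in\cN$ by Lemma~\ref{hole}, the result follows.
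\end{proof}

For $0<\rho\le1$, let $\cK(\rho)$ be the set of vectors $x\in\cN$ which can be written as
\[
x=g+r\qquad\text{with}\quad g\in\cM\quad\text{and}\quad 0\preceq r\preceq\rho x .
\]
This is a convex cone which grows with $\rho$, and $\cK(1)=\cN$.

\begin{lem}\label{K}\quad
\begin{enumerate}
\item $\cN_\delta\subseteq\cK(1-\delta^2)$.
\item If $\Lambda$ is linear, $\Lambda(\cM)\subseteq\cM$ and $\Lambda(\cN)\subseteq\cK(\rho')$, then $\Lambda(\cK(\rho))\subseteq\cK(\rho\rho')$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x\in\cN_\delta$, take $g=\delta\alpha(x)\omega$. Then $\delta^2x\preceq g\preceq x$ by (a), which gives (i).

For (ii), let $x=g+r\in\cK(\rho)$, and write $\Lambda(r)=g'+r'$ with $g'\in\cM$ and $0\preceq r'\preceq\rho'\Lambda(r)$. Then $\Lambda(x)=(\Lambda(g)+g')+r'$. Since $\Lambda$ preserves $\cN$, we have $r'\preceq\rho\rho'\Lambda(x)$.
\end{proof}

\begin{theo}\label{decay}
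There is a constant $\lambda\in(0,1)$ such that $[X]\in\cK(\lambda^{k(X)+1})$ for every proper quad $X$ with $k(X)\ge2$.
\end{theo}

\begin{proof}
Choose a constant $\gamma\in(0,1)$ such that $\gamma\le c_i'/c_i\le1/\gamma$ always holds in Lemma~\ref{expand}, and define $\lambda$ by $\lambda^8=\max\{1-\delta^2,1-\gamma^2\}$. We use induction on $k=k(X)$. For $k\le7$ the result follows from (c) and Lemma~\ref{K}(i). Let $k\ge8$. All linear maps used below preserve $\cM$, by Lemma~\ref{dual}.

\step{Case 1} $X=Y\circ Z$, where we may assume that $k(Y)\ge k(Z)$.

Let $\Lambda(x)=x\circ[Z]$. If $k(Z)\le1$, then $\Lambda(\cN)\subseteq\cN_\delta\subseteq\cK(\lambda^8)$ by (b). If $k(Z)\ge2$, then $[Z]\in\cK(\lambda^{k(Z)+1})$, and multiplication by any $x\in\cN$ preserves this cone, by Lemma~\ref{K}(ii) with $\rho'=1$. So $\Lambda(\cN)\subseteq\cK(\lambda^{k(Z)+1})$ in both cases. By Lemma~\ref{K}(ii),
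\[
[X]=\Lambda([Y])\in\cK(\lambda^{k(Y)+k(Z)+2})=\cK(\lambda^{k+1}).
\]

\step{Case 2} $X$ is prime but not reduced.

In (\ref{case2}) we have $[X]=\Lambda([Y])$, where $\Lambda=\Lambda_{X_0,v_0}$ and $v_0$ is the new vertex of $X_0$. This map sends $\ww,\dd_1,\dd_2$ to $[X_0],[X_1],[X_2]$. By induction, $\Lambda(\cN)\subseteq\cK(\lambda^{k-k(Y)+1})$ and $[Y]\in\cK(\lambda^{k(Y)+1})$. Hence $[X]\in\cK(\lambda^{k+2})$.

\step{Case 3} $X$ is reduced.

The vector $g$ of Lemma~\ref{expand} lies in $\cM$ by Lemma~\ref{dual}. Put
\[
x=[X]-\gamma g=\sum_i(c_i-\gamma c_i')[X_i].
\]
Here $0\le c_i-\gamma c_i'\le(1-\gamma^2)c_i$ and $k(X_i)\ge k-6\ge2$. So $x\in\cK(\lambda^{k-5})$ and $x\preceq\lambda^8[X]$. Write $x=g'+r$ with $g'\in\cM$ and $0\preceq r\preceq\lambda^{k-5}x$. Then $[X]=(\gamma g+g')+r$ and $r\preceq\lambda^{k+3}[X]$, as required.
\end{proof}

To show that the golden root is unique, we also need a bound on derivatives with respect to $t$.

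\begin{lem}\label{deriv}
There is a constant $K$ such that $\bigl|\frac{d}{dt}\alpha([X])\bigr|\le K\,k(X)\,\alpha([X])$ on $J$ for every proper quad $X$ with $k(X)\ge1$.
\end{lem}

\begin{proof}
Let $[X]'$ be obtained by differentiating the coordinates $x_0,x_1,x_2$ of $[X]$. As $\frac d{dt}\alpha([X])=\alpha([X]')-x_0$, it suffices to find $K\ge1$ with
\begin{equation}\label{dbound}
\pm[X]'\preceq K(k-1)[X],\qquad k=k(X).
\end{equation}
For $k=1$ we have $[X]'=0$. For $2\le k\le7$, (\ref{dbound}) holds for large $K$ by Theorem~\ref{cone} and compactness. For $k\ge8$ we use induction, with the same three cases.

In Case~1, $[X]'=[Y]'\circ[Z]+[Y]\circ[Z]'+B([Y],[Z])$, where the bilinear map $B$ comes from differentiating the multiplication table. By Lemma~\ref{product} and compactness, $\pm B(y,z)\preceq K\,y\circ z$ for all $y\in\cN$ and $z\in\cN\cup\{\dd_2\}$ if $K$ is large. With $k(Y)\ge k(Z)$, the three terms are therefore bounded by $K(k(Y)-1)[X]$, $Kk(Z)[X]$ and $K[X]$, whose sum is $K(k-1)[X]$.

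In Case~2, the induction hypothesis gives $|y_i'|\le K(k(Y)-1)y_i$ and $\pm[X_i]'\preceq K(k-k(Y))[X_i]$. Differentiating (\ref{case2}) gives (\ref{dbound}).

In Case~3, we have $|dc_i/dt|\le Kc_i$ if $K$ is large, and $\pm[X_i]'\preceq K(k-2)[X_i]$. Differentiating (\ref{exp}) gives (\ref{dbound}).
\end{proof}

\section{The golden root}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T$ be a $4$-connected triangulation with $n$ vertices, where $n$ is large. Regard $Q=Q(T)$ as a polynomial in $t$, and let $t_0=\tau^2-2=0.618\cdots$. By Theorem~\ref{known}, we need only find the roots of $Q$ in $J$.

\step{Claim 1} $Q=\sum_j\langle y,[X_j]\rangle$, where the $X_j$ are proper quads with $k(X_j)\ge(n-4)/2$, and $y$ is either $\pp$ or the vector of a proper quad with at least one inner vertex.

If $T$ has a separating $4$-cycle, then its two sides are proper quads. Let $X_1$ be the larger side and $y$ be the vector of the other. Otherwise $T$ has no vertex of degree $4$, so it has a vertex $v$ of degree $5$, with neighbours $v_1,\dots,v_5$. Let $X_j$ be $T-v$ with the edge $v_{j-1}v_{j+1}$ added, drawn with the remaining quadrilateral as the outer face. It is proper because $T$ has no separating $4$-cycle, and $k(X_j)=n-5$. By (\ref{sum5}), $Q=\sum_j\langle\pp,[X_j]\rangle$. So Claim~1 holds.

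\medskip
Put $S(t)=\sum_j\alpha(y)\alpha([X_j])>0$ and $\rho=\lambda^{(n-2)/2}$. We may assume that $\rho\le1/2$.

\step{Claim 2} For $t\in J\setminus\{t_0\}$,
\begin{equation}\label{sign}
\operatorname{sgn}(t_0-t)\,Q(t)\ \ge\ \Bigl(\frac\delta2|t-t_0|-\rho\Bigr)S(t).
\end{equation}

By (a) and Corollary~\ref{uniform}, either $y\in\cN_\delta$ or $y=\ww$. As $\alpha(\ww)<2$, in both cases $y-\frac\delta2\alpha(y)\omega\in\cN^+$. By Theorem~\ref{decay}, $[X_j]=g+r$ with $g\in\cM$ and $0\preceq r\preceq\rho[X_j]$. The definition of $\cM$ and (\ref{omega}) give
\[
\eta\langle y,g\rangle\ \ge\ \frac\delta2\,\eta^2\alpha(y)\alpha(g)\ \ge\ \frac\delta4\,\eta^2\alpha(y)\alpha([X_j]).
\]
The numbers in (\ref{gram}) have absolute value at most $1$, so
\begin{equation}\label{upper}
|\langle y,x\rangle|\le\alpha(y)\alpha(x)\qquad\text{for all }x\in\cN .
\end{equation}
In particular, $|\langle y,r\rangle|\le\rho\,\alpha(y)\alpha([X_j])$. Since $\eta=(t_0-t)(1+t+t_0)$ and $1+t+t_0>2$, summing over $j$ proves Claim~2.

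\medskip
Thus $Q$ has a root in $J$, and every such root is within $2\rho/\delta$ of $t_0$. For any fixed $\theta\in(\sqrt\lambda,1)$, this is at most $\theta^n$ when $n$ is large. Let $h=n^{-7}$, and take $n$ so large that $\rho\le\delta h/4$. The next claim completes the proof.

\step{Claim 3} $Q'(t)<0$ whenever $|t-t_0|\le h$.

By Lemma~\ref{deriv}, $|S'|\le K_1nS$ on $J$ for a constant $K_1$. Put $C=e^{K_1}$ and $S_0=S(t_0)$. On the interval $I=[t_0-1/n,\,t_0+1/n]\subseteq J$ we have $S_0/C\le S\le CS_0$, and so $|Q|\le CS_0$ by (\ref{upper}).

Markov's inequality (see~\cite{bor}) states that $\max|R'|\le(2n^2/\ell)\max|R|$ for a polynomial $R$ of degree at most $n$ on an interval of length $\ell$. Applying it twice gives $|Q''|\le Cn^6S_0$ on $I$.

By (\ref{sign}), $Q(t_0-h)-Q(t_0+h)\ge\delta hS_0/(2C)$. So $Q'\le-\delta S_0/(4C)$ at some point of $[t_0-h,t_0+h]$. Across this interval $Q'$ changes by at most $2hCn^6S_0=2CS_0/n$. Hence Claim~3 holds for large $n$.
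\end{proof}

\noindent{\bf Remark}: For the bipyramid $B_m$ over a cycle of length $m$, the usual formula for its chromatic polynomial reads
\[
t(1+t)\,Q(B_m)=\eta-(-t)^m-(1+t)s^m .
\]
Its golden root is therefore $\tau^2-(1+o(1))(-\tau)^{-m}/\sqrt5$. So the root can lie on either side of $\tau^2$, and Theorem~\ref{main} cannot hold with $\theta<1/\tau$.

\medskip
The next consequence needs no connectivity assumption.

\begin{cor}\label{accum}
For each $\varepsilon>0$, only finitely many real numbers $q\le2.62$ with $|q-\tau^2|\ge\varepsilon$ are flow roots of bridgeless planar cubic graphs. Hence $\tau^2$ is the smallest accumulation point of the real flow roots of these graphs, and also of the real chromatic roots of triangulations.
\end{cor}

\begin{proof}
Apply Lemma~\ref{factor} repeatedly to edge-cuts which separate cycles, suppressing vertices of degree $2$. This shows that each flow root other than $1,2,3$ is a chromatic root of a $4$-connected triangulation. The first statement now follows from Theorems~\ref{main} and~\ref{known}. The golden roots tend to $\tau^2$ and differ from it by (\ref{tutte}), so $\tau^2$ is an accumulation point.
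\end{proof}

Finally, we show that a single crossing destroys the golden root. Here there are no exceptional graphs.

\begin{theo}\label{cross}
A cyclically $4$-edge-connected cubic graph $G$ with crossing number $1$ has no flow root in $(2,2.62]$.
\end{theo}

\begin{proof}
Draw $G$ with one crossing; the two crossing edges have no common end. Let $H$ be the plane graph obtained by making the crossing a vertex $z$. For $U\subseteq V(G)$ with $|U|\ge2$, at least four edges of $H$ leave $U$. Indeed, this already holds in $G$ if $|V(G)\setminus U|\ge2$, and in the remaining two cases the number is at least $5$ or exactly $4$. Also $H-z$ is connected. Hence the dual of $H$, with the face $z$ outside, is a proper quad $X$. As $|V(G)|\ge6$, we have $k(X)\ge2$.

The nowhere-zero $\mathbb Z_q$-flows of $G$ correspond to the proper colourings of $X$ which give $u_1,u_2,u_3,u_4$ the colours $0,a,a+b,b$ for some $a,b\ne0$. Over these boundary colourings, the function $1$ has sum $(q-1)^2$ and each $e_i$ has sum $q-1$. With $[X]=(x_0,x_1,x_2)$, it follows that
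\[
F(G,q)=(-1)^{k(X)}(q-1)(q-2)(sx_0+x_1+x_2).
\]
This is non-zero for $t\in J$ by Theorem~\ref{cone}, and Theorem~\ref{known} covers the rest of the interval.
\end{proof}

We end with a conjecture suggested by Theorem~\ref{cross}. Together with Theorem~\ref{main}, it would give Jackson's extension of Conjecture~\ref{con-w}(i) to all cyclically $4$-edge-connected cubic graphs.

\begin{con}
No non-planar cyclically $4$-edge-connected cubic graph has a flow root in $(2,\tau^2]$.
\end{con}

\end{document}
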